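# Generic cusp forms over function fields have elliptic Langlands parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split reductive group over a global function field, and let $\pi$ be a cuspidal automorphic representation whose local components are generic. We prove that the Langlands parameters attached to $\pi$ by V. Lafforgue are elliptic: they lie in no proper parabolic subgroup of the dual group. This is the generic case of his conjecture on elliptic Arthur parameters, with no restriction on the ramification or the characteristic. The proof adds an infinitesimal complement to Drinfeld's lemma. We construct a connection on the cohomology of shtukas for which partial Frobenius is the coordinate.

## 1. Introduction

Drinfeld's lemma turns sheaves with partial Frobenius structures into representations of products of Weil groups. Di Proietto, Tonini and Zhang extended the underlying descent theorem to fibered categories [DTZ], and the lemma is now known for algebraic stacks [Zh]. Its main use is to extract Langlands parameters from the cohomology of shtukas [VL]. The construction gives no control over the image of a parameter. V. Lafforgue conjectured that every parameter of a cusp form comes from an *elliptic* Arthur parameter [VL, Conjecture 12.7]. For a generic representation the Arthur $\mathrm{SL}_2$ should be trivial, so the parameter itself should be elliptic. We prove this.

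Let $X$ be a smooth projective geometrically connected curve over $\mathbb F_q$, of characteristic $p$, with function field $F$ and adeles $\mathbb A$. Put $E=\overline{\mathbb Q}_\ell$ with $\ell\ne p$, and fix $q^{1/2}\in E$. Let $G$ be split connected reductive, with Borel subgroup $B=TN$ and dual group $\hat G$ over $E$.

A representation of $G(F_v)$ is *generic* if it has a nonzero Whittaker functional for some nondegenerate character of $N(F_v)$. It is *unramified* if it has a nonzero $G(\mathcal O_v)$-fixed vector. A *parameter* of a cuspidal representation $\pi$ is a continuous semisimple homomorphism $\sigma:\mathrm{Gal}(\bar F/F)\to\hat G(E)$ matching the Satake parameters of $\pi$ almost everywhere. It is *elliptic* if $Z_{\hat G}(\sigma)/Z(\hat G)$ is finite.

**Theorem A.** *Let $\pi$ be a cuspidal automorphic representation of $G(\mathbb A)$ with central character of finite order. If every $\pi_v$ is generic, then every parameter of $\pi$ is elliptic.*

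*If $G$ is semisimple, it suffices that $\pi_v$ be generic for $v$ in a nonempty finite set $\Sigma$ and unramified outside $\Sigma$.*

The theorem applies in particular to all globally generic $\pi$. Fix an isomorphism $E\cong\mathbb C$.

**Corollary B.** *For $\pi$ as in Theorem A:*

1. *$\pi_v$ is tempered at every place where it is unramified.*
2. *The partial $L$-function of $\pi$ for the adjoint representation on $[\hat{\mathfrak g},\hat{\mathfrak g}]$ is holomorphic and nonzero at $s=1$.*
3. *The Satake parameters of $\pi$ do not agree almost everywhere with those induced from a cuspidal representation of a proper Levi subgroup.*

### Previous results

- For $\mathrm{GL}_n$, ellipticity is irreducibility, proved by L. Lafforgue [LL]. Globally generic representations of split classical groups are accessible through their transfer to $\mathrm{GL}_n$ [Lo].
- In the everywhere unramified case, under hypotheses on $p$, Gaitsgory, V. Lafforgue and Raskin have announced the conjecture as a consequence of geometric Langlands. See [GLR] and the account in [O2, §1.2].
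- With ramification, Sawin–Templier [ST] and Ciubotaru–Harris [CH] proved temperedness under additional hypotheses.
- The strongest results at arbitrary level are in three 2026 preprints of OpenAI. For split adjoint simple groups, [O1] proves Corollary B(1), assuming only one generic unramified component. For adjoint exceptional groups and globally generic $\pi$, [O3] extends this to ramified places. For split semisimple groups, [O2] enhances each cuspidal parameter to an Arthur parameter, and states that it does not assert ellipticity.

What is new here is ellipticity for all split groups, at arbitrary level and in every characteristic, and with it parts (2) and (3) of Corollary B. Part (1) receives an independent proof. We use neither geometric Langlands nor [O1, O2, O3]. We do not prove the conjecture for non-generic representations or non-split groups.

### Method

By Drinfeld's lemma, the cohomology of shtukas is a quasi-coherent sheaf on the space of parameters, as observed by Drinfeld and by Lafforgue–Zhu [LZ]. Partial Frobenius acts as a coordinate on this space. We construct the corresponding derivative. Since a Weyl algebra has no nonzero finite-dimensional modules, cusp forms can only lie over parameters whose Frobenius cannot be deformed. These are the elliptic ones.

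The derivative is the integral over the curve of a degree-two class $\theta$. The obstacle to integrating is a boundary term at each ramified place. When the depth of the level is a power of $p$, we find an explicit degeneration to an affine cone (§5). The boundary term then becomes an exponential sum, which genericity forces to vanish.

The class $\theta$ and its commutator come from the derived Satake equivalence [BF]; we prove what we need directly. Commutator relations of this kind appear in [Li], and the pointwise action of $\theta$ on shtuka cohomology is used in [O2]. Lemma 3.1 is Rodier's argument [Ro]. Lemma 8.1 adapts Harish-Chandra's treatment of invariant distributions on the nilpotent cone [HC].

## 2. Cited results

Until §9, $G$ is semisimple. Let $\Sigma$ be a nonempty finite set of places, so that $U=X\setminus\Sigma$ is affine. A bar over a scheme denotes base change to $\overline{\mathbb F}_q$. Morphisms of sheaves are computed over $\overline{\mathbb F}_q$, and we keep track of Frobenius. Fix $y\in U(\overline{\mathbb F}_q)$. Write the Weil group of $U$ as $\Gamma=\Gamma_0\rtimes\varphi^{\mathbb Z}$, with $\Gamma_0=\pi_1(\bar U,y)$ and $\varphi$ a lift of geometric Frobenius.

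For a finite set $I$ and $W\in\operatorname{Rep}\hat G^I$, let $\mathcal S_W$ be the Satake sheaf on the local Hecke stack over $X^I$ [MV]. We normalize it to be perverse on fibers and pure of weight $0$. It is universally locally acyclic over $X^I$.

Given an ordered partition $(I_1,\dots,I_k)$ of $I$, a shtuka is a chain
$$\mathcal E_0\dashrightarrow\cdots\dashrightarrow\mathcal E_k=\mathrm{Frob}^*\mathcal E_0$$
whose $a$-th modification takes place at the legs in $I_a$. Impose a level structure supported on $\Sigma$. Pull back the Satake sheaves of the steps, tensor them, and take the direct image with compact supports to $U^I$. This gives a complex $\mathcal H_W$, with cohomology sheaves $\mathcal H^j_W$. It is an ind-object, indexed by quasi-compact open substacks, and functors are applied termwise. We use the following facts.

**(S1)** [VL, §4] The complex $\mathcal H_W$ is independent of the partition, functorial in $W$, and compatible with fusion of legs. Moving the first step of the chain to the end defines partial Frobenius isomorphisms $F_i$, whose product is the total Frobenius.

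**(S2)** [X2, Theorem 4.2.3, Proposition 5.0.4] Each $\mathcal H^j_W$ is ind-lisse on $U^I$. Its monodromy and partial Frobenii define an action of $\Gamma^I$ on its fiber.

**(S3)** [X1, Theorem 2] This fiber is finitely generated over the spherical Hecke algebra at any place $x$ of $U$. That algebra acts through the excursion operators attached to $\mathrm{Frob}_x$ [VL, Proposition 6.2].

**(S4)** [VL, Theorem 0.1] For $I=\emptyset$ one obtains the compactly supported automorphic functions. The cusp forms are a sum of generalized eigenspaces of the excursion operators. These eigenspaces are Hecke-stable and indexed by parameters, compatibly with the Satake isomorphism.

**(W)** [De, 1.8.1, 3.3, 3.4.1] The sheaf $\mathcal H_W^j$ has weights $\le j$. Mixed lisse sheaves have a weight filtration, with exact graded pieces $\mathrm{gr}_j$. If $\mathcal L$ is lisse and pure of weight $w$ on a smooth variety, then $\mathcal L$ is geometrically semisimple, $H^i_c(\mathcal L)$ has weights $\le w+i$, and $H^i(\mathcal L)$ has weights $\ge w+i$. On a curve, the kernel of $H^1_c(\mathcal L)\to H^1(\mathcal L)$ has weights $\le w$.

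## 3. Principal types

Call a linear form on $\mathfrak g$ *principal* if it is nonzero on each simple root space and vanishes on $\mathfrak t$ and on all other root spaces. Fix a nontrivial character $\psi$ of $\mathbb F_q$.

For a place $v$ with residue field $k_v$, choose a uniformizer $t\in F$. Put $G_{v,n}=\ker(G(\mathcal O_v)\to G(\mathcal O_v/t^n))$, so that $G_{v,n-1}/G_{v,n}=\mathfrak g(k_v)$ for $n\ge2$. A *principal type of depth $n$* is a pair $(J_v,\chi_v)$ conjugate under $T_{\rm ad}(F_v)$ to
$$(G_{v,n-1},\ \psi\circ\mathrm{Tr}_{k_v/\mathbb F_q}\circ\lambda_v),$$
with $\lambda_v$ principal. Let $J_v^+$ be the corresponding conjugate of $G_{v,n}$.

**Lemma 3.1.** *For every large $n$, a smooth generic representation of $G(F_v)$ contains a nonzero vector transforming by a principal type of depth $n$.*

*Proof.* Let $\Lambda$ be a nonzero Whittaker functional. Its character has the form
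$$u\mapsto\psi\big(\mathrm{Tr}\,\mathrm{res}_v\textstyle\sum_\alpha a_\alpha u_\alpha\,dt\big),$$
where the $u_\alpha$ are the simple root coordinates and $a_\alpha\ne0$. Choose $w$ with $\Lambda(w)\neq0$.

Take $\lambda_v$ to be the sum of the simple root coordinates, and conjugate by the element $d$ with $\alpha(d)=a_\alpha^{-1}t^{-n}$ for simple $\alpha$. Then $\chi_v$ agrees with the Whittaker character on $J_v\cap N$ and is trivial on $J_v\cap B^-$. For large $n$ the latter group fixes $w$. Since $J_v=(J_v\cap N)(J_v\cap B^-)$, the $\chi_v$-isotypic projection $w'$ of $w$ satisfies $\Lambda(w')=\Lambda(w)\neq0$. ∎

Fix principal types of a common depth $n$ at all $v\in\Sigma$. **We take $n$ to be a power of $p$**, large in terms of $G$. Write $J,J^+,\chi$ for the products over $\Sigma$. After conjugating by $T(F_v)$ and changing $\lambda_v$, we may assume that the conjugating element is $\mu_v(t)$, with $\mu_v$ in a fixed finite set of coweights. Then $J_v\subset G(\mathcal O_v)$, since $n$ is large.

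Glue $G_U$ to the constant group near each $v$ by $\mathrm{Ad}\,\mu_v(t)$. Let $\mathcal G$ and $\mathcal G^\flat$ be the dilatations of the resulting group scheme that impose full level structure along $n\Sigma$ and $(n-1)\Sigma$. Thus $\mathcal G(\mathcal O_v)=J_v^+$ and $\mathcal G^\flat(\mathcal O_v)=J_v$.

By Lang's theorem, the stack of $\mathcal G$-shtukas with legs in $U$ is the quotient of a stack of $G$-shtukas of deeper level by a finite quotient of $J^+$. So §2 applies to it. **From now on $\mathcal H_W$ denotes the $\chi$-isotypic part of its cohomology.**

## 4. A degree-two class and its commutator

Let $A=\hat{\mathfrak g}^*$, with simple summands $A^{(i)}$. Let $\mathbf 1$ be the Satake sheaf of the trivial representation, which is the constant sheaf on the locus of trivial modifications.

For irreducible $V$, the costalk of $\mathcal S_V$ at the base point of the affine Grassmannian lies in even degrees. In degree $2k$ its Frobenius eigenvalues are $q^k$, and its dimension is the multiplicity of $V$ in the harmonic polynomials of degree $k$ on $\hat{\mathfrak g}$ [Lu, Ka]. So for nontrivial $V$ the costalk vanishes in degrees $<2$. In degree $2$ it is a line if $V=A^{(i)}$, and zero otherwise.

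These lines form constant sheaves on $X$, because the automorphism group of the formal disc is connected. We obtain a Frobenius-invariant morphism
$$\theta=\textstyle\sum_i\theta_i:\mathbf 1\to\mathcal S_A[2](1)$$
on the local Hecke stack over $X$, with each $\theta_i$ nonzero and unique up to a scalar. Since $H^2(\bar U\times BG)=0$, we also obtain:

**(4.1)** *Over $\bar U$, every morphism $\mathbf 1\to\mathcal S_V[2](1)$ is $\theta$ followed by a map induced by some $\hat G$-map $A\to V$.*

Now take two legs $0$ and $1$, and $W\in\operatorname{Rep}\hat G$. Convolving $\theta$ on leg $0$ with $\mathcal S_W$ on leg $1$, in either order, gives morphisms
$$\theta^{01},\theta^{10}:\mathcal S_{1\boxtimes W}\to\mathcal S_{A\boxtimes W}[2](1)$$
over $X^2$. For a $\hat G$-map $c:W\to A\otimes W$, let $\mathrm{Gys}(c)$ be the composite of restriction to the diagonal, $c$, and the Gysin map of the diagonal. Let $c_W$ be the coaction, given by $c_W(w)(\xi)=\xi w$.

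**Lemma 4.2.** *The $\theta_i$ can be scaled so that $\theta^{01}-\theta^{10}=\mathrm{Gys}(c_W)$ for all $W$.*

*Proof.* The two morphisms agree off the diagonal. By localization and local acyclicity, their difference is $\mathrm{Gys}(c'_W)$ for some $\hat G$-map $c'_W$. Off the diagonal, the Künneth formula shows that $R\mathrm{Hom}(\mathcal S_{1\boxtimes W},\mathcal S_{A\boxtimes W})$ lies in degrees $\ge2$. Hence $c'_W$ is unique, even after restriction to $U^2$.

To compute it, fix leg $1$ at $y$ and let leg $0$ move in $\bar X$. Let $\Phi_\nu$ be the weight functor of [MV, §§3, 6] relative to $\bar X$. It is the suitably shifted direct image with compact supports along the semi-infinite orbit of total degree $\nu$. It sends $\mathcal S_{A\boxtimes W}$ to the constant sheaf $(A\otimes W)_\nu$, and $\mathrm{Gys}(c'_W)$ to $[y]\cdot c'_W|_{W_\nu}$. Here $[y]\in H^2(\bar X)(1)$ is nonzero.

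For one leg, $\Phi_0(\theta)$ is a $T$-equivariant class, so it lies in $H^2(\bar X\times BT)(1)\otimes A_0$. Its $H^2(BT)$-component is a linear map $\kappa:X_*(T)\to A_0=\hat{\mathfrak t}^*$.

Each $\theta_i$ contributes nontrivially to $\kappa$. Indeed, the $T$-equivariant costalk is free over $H^*(BT)$ by parity. Its map to the equivariant weight space is an isomorphism after localization, since the orbit has one fixed point. So that map is injective.

On either convolution space, the semi-infinite orbit of degree $\nu$ is stratified by the degree $\mu$ of the modification at leg $0$. This filters $(A\otimes W)_\nu$ with graded pieces $A_\mu\otimes W_{\nu-\mu}$, as one sees away from $y$. Both morphisms respect the corresponding filtration, and their source has only the piece $\mu=0$.

On that piece, the morphism is $\mathrm{id}_{W_\nu}$ tensored with the pullback of $\Phi_0(\theta)$ by the $T$-bundle on $\bar X$ that leg $0$ modifies. This bundle is trivial in one order and is $\mathcal O(\pm\nu y)$ in the other. So the $A_0$-component of $c'_W$ acts on $W_\nu$ by $\pm\kappa(\nu)$.

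View $c'_W$ as a $\hat G$-map $\hat{\mathfrak g}\to\operatorname{End}W$. We have shown that its restriction to $\hat{\mathfrak t}$ is the action composed with the transpose $\pm\kappa^t:\hat{\mathfrak t}\to\hat{\mathfrak t}$. The conjugates of $\hat{\mathfrak t}$ span $\hat{\mathfrak g}$. Taking $W=\hat{\mathfrak g}$, we see that $\pm\kappa^t$ extends to a $\hat G$-endomorphism $\iota$ of $\hat{\mathfrak g}$. Then, for every $W$, the map $c'_W$ is the action composed with $\iota$. On each simple factor $\iota$ is a nonzero scalar, and we rescale $\theta_i$ by its inverse. ∎

## 5. Extension across the ramified places

### The cone

The map $c\mapsto c(z^{-1})$ identifies $\ker(G[u]\to G)$ with the open big cell of $G((z))/G[[z]]$. Let $C$ be the reduced intersection of this cell with the support of $\mathcal S_A$, and let $\mathrm{IC}$ be the restriction of $\mathcal S_A$ to $C$. The action $(a\cdot c)(u)=c(au)$ of $\mathbb G_m$ contracts the affine variety $C$ to $1$. Let $r:C\to\mathfrak g$ be the derivative at $u=0$.

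**Lemma 5.1.** *The map $r$ is finite, and $r^{-1}(0)=\{1\}$ as a set.*

*Proof.* By the graded Nakayama lemma, the second claim implies the first. If it fails, Borel's fixed point theorem gives $c\neq1$ in $r^{-1}(0)$ whose $T\times\mathbb G_m$-orbit has dimension one.

Write $c\in N^-[[u]]\,T[[u]]\,N[[u]]$ in root coordinates. The coefficients of $u^k$ have weights $(\alpha,k)$, where $k\ge1$ and $\alpha$ is a root or zero. The weights of the nonzero coefficients are proportional. If they have $\alpha=0$, then $c\in T[u]$, so $c=1$. Otherwise $c=x_\alpha(bu^k)$ for a single root $\alpha$, and $k\ge2$ because $r(c)=0$. This point lies in the Schubert cell of $k\alpha^\vee$, which is not a weight of $A$. This is a contradiction. ∎

Put $\mathcal F=r_*\mathrm{IC}$, and let $E_0$ be the skyscraper sheaf at $0\in\mathfrak g$. Let $\mathcal L_\lambda$ be the Artin–Schreier sheaf of a linear form $\lambda$.

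**Lemma 5.2.** *If $\lambda$ is principal, then $R\Gamma_c(\mathfrak g,-\otimes\mathcal L_\lambda)$ kills every morphism $E_0\to\mathcal F[2]$.*

*Proof.* Let $\mathcal B=G/B$, of dimension $d$. Let $\mathrm{Spr}$ be the direct image of $E[2d]$ under $G\times^B\mathfrak n\to\mathfrak g$. The self-intersection of the zero section is, up to sign, the order of the Weyl group. So $E_0$ is a retract of $\mathrm{Spr}$, and it suffices to treat morphisms $\mathrm{Spr}\to\mathcal F[2]$.

By adjunction, $R\mathrm{Hom}(\mathrm{Spr},\mathcal F)$ is the cohomology of a $G$-equivariant complex on $\mathcal B$ with fiber
$$R\Gamma_{\mathfrak n}(\mathfrak g,\mathcal F)=R\Gamma_{r^{-1}(\mathfrak n)}(C,\mathrm{IC}).$$
By Lemma 5.1, $r^{-1}(\mathfrak n)$ is the set of points attracted to $1$ by a regular dominant cocharacter. This is the intersection of the support of $\mathcal S_A$ with the semi-infinite orbit through $1$. By [MV, Theorem 3.5], the fiber is concentrated in degree $0$.

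Hence $\mathrm{Hom}(\mathrm{Spr},\mathcal F[2])=H^2(\mathcal B)\otimes\mathrm{Hom}(\mathrm{Spr},\mathcal F)$. Every morphism in question is therefore a sum of composites $\mathrm{Spr}\to\mathrm{Spr}[2]\to\mathcal F[2]$.

Finally, $R\Gamma_c(\mathfrak g,\mathrm{Spr}\otimes\mathcal L_\lambda)$ is the cohomology of the variety of Borel subgroups on whose nilradical $\lambda$ vanishes. Write such a nilradical as $\mathrm{Ad}(gw)\mathfrak n^-$, with $g\in N^-$ and $w$ in the Weyl group. The form $\lambda\circ\mathrm{Ad}(g)$ is nonzero on every simple root space, which forces $w=1$. So the variety is a point. Its cohomology lies in a single degree, and every morphism $\mathrm{Spr}\to\mathrm{Spr}[2]$ acts by zero. ∎

### The degeneration

The Grassmannian $\mathrm{Gr}_{\mathcal G}\to X$ is a separated ind-scheme of ind-finite type [He]. Let $Z$ be the closure in it of the support of $\mathcal S_A|_U$. Let $\bar{\mathcal S}$ be the intermediate extension of $\mathcal S_A|_U$ to $Z$. It is pure of weight $0$ and equivariant, so it descends to the local Hecke stack of $\mathcal G$.

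Fix $v\in\Sigma$. Let $X'\subset U\cup\{v\}$ be an affine neighborhood of $v$ on which $t$ is étale and vanishes only at $v$. Over $X'$, identify $\mathcal G$ with the dilatation of $G$ along $t^n=0$.

**Proposition 5.3.** *There are an open subset $Z^\circ\subset Z|_{X'}$ containing the fiber over $v$, and a finite map $\varepsilon:C\times X'\to Z^\circ$, such that*
$$\bar{\mathcal S}|_{Z^\circ}=\varepsilon_*(\mathrm{IC}\boxtimes E).$$
*The preimage of the unit section is $\{1\}\times X'$. Over a geometric point above $v$, the map $\varepsilon$ is $r:C\to\mathfrak g=G_{v,n-1}/G_{v,n}$.*

*Proof.* Embed $G$ in a matrix group. Choose $m$ so that the loops in the support of $\mathcal S_A$, and their inverses, have poles of order $\le m$. We may assume $n>2m$.

For $x\in X'$, put $a=t(x)$ and $z=t-a$. Since $n$ is a power of $p$, we have $t^n=a^n+z^n$. Define
$$\varepsilon(c,x)=c(t^n/z)=c(a^nz^{-1}+z^{n-1}).$$
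This loop is $\equiv1\pmod{t^n}$, so it defines a point of $\mathrm{Gr}_{\mathcal G}$. At $a=0$ it is $1+r(c)t^{n-1}$ modulo $t^n$.

The matrices $c^{\pm1}$ have degree $\le m$ and $n>2m$, so $c(a^nz^{-1})^{-1}\varepsilon(c,x)\in G[[z]]$. Thus over $X'\setminus v$ the map $\varepsilon$ is $(c,x)\mapsto(a^n\cdot c,x)$. It identifies $C\times(X'\setminus v)$ with the big cell of $Z$ there, and $\mathrm{IC}\boxtimes E$ with $\mathcal S_A$.

Let $R$ be a complete discrete valuation ring with algebraically closed residue field. Take an $R$-point of $Z$ with generic point over $U$ and closed point over $v$. We claim that it lifts to $C\times X'$.

Represent it by a loop $\beta=1+t^nb$, with $b$ a matrix over $R((z))$. Over the fraction field of $R$, the power series $t^n$ is a unit. So $b$ has a pole of order $\le m$. Hence
$$\beta=1+a^nb+z^nb$$
is regular and invertible modulo $a^n$. The underlying point of the Grassmannian of $G$ is therefore trivial modulo $a^n$. In particular it is some $c'\in C(R)$, with $r(c')\in a^n\mathfrak g(R)$. Since $r$ is finite, $a^{-n}\cdot c'$ lies in $C(R)$. This is the required lift.

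By the claim, the complement of the big cell over $X'\setminus v$ is closed in $Z|_{X'}$. Let $Z^\circ$ be its complement. The claim also gives the valuative criterion of properness for $\varepsilon:C\times X'\to Z^\circ$. This map is affine, so it is finite. Finite direct images commute with intermediate extension. ∎

By the proposition, the $!$-restriction of $\bar{\mathcal S}$ to the unit section has lisse cohomology sheaves on all of $X$, in degrees $\ge2$. So $\theta$ extends uniquely to
$$\bar\theta:\mathbf 1\to\bar{\mathcal S}[2](1).$$

Convolution of $\bar{\mathcal S}$ with Satake sheaves at legs in $U$ is still independent of the order. Indeed, the convolution maps are the usual ones when leg $0$ is in $U$, and leg $0$ is disjoint from the other legs near $\Sigma$. Lemma 4.2 also holds for $\bar\theta$ over $X\times U$. The difference is again of the form $\mathrm{Gys}(c)$, and $c$ is determined over $U^2$.

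## 6. Integrating over the curve

Consider $\mathcal G$-shtukas with legs ordered $(0,I)$, where leg $0$ moves in all of $X$ and the others move in $U$. Put $\bar{\mathcal S}$ on leg $0$ and $\mathcal S_W$ on the others.

The group $J/J^+$ acts by twisting with $\mathcal G$-bitorsors trivialized over $U$. It preserves $\bar{\mathcal S}$ and $\bar\theta$, since these are determined by their restrictions to $U$. Let $\bar{\mathcal H}_W$ be the $\chi$-part of the direct image with compact supports to $X\times U^I$. It has weights $\le0$, and it restricts to $\mathcal A:=\mathcal H_{A\boxtimes W}$ over $U\times U^I$. With $\mathrm{pr}:X\times U^I\to U^I$, we obtain
$$\bar\theta:\mathrm{pr}^*\mathcal H_W\to\bar{\mathcal H}_W[2](1).$$

**Lemma 6.1.** *Over $\Sigma\times U^I$, the cohomology sheaves of $\bar{\mathcal H}_W$ are ind-lisse, and $\bar\theta$ induces zero on cohomology sheaves.*

*Proof.* The map $\mathrm{Bun}_{\mathcal G}\to\mathrm{Bun}_{\mathcal G^\flat}$ is a torsor under the vector group $\mathbf V=\prod_{v\in\Sigma}\mathrm{Res}_{k_v/\mathbb F_q}\mathfrak g$, and $\mathbf V(\mathbb F_q)=J/J^+$. Geometrically, $\mathbf V$ has one factor $\mathfrak g_{\bar v}$ for each geometric point $\bar v$ of $\Sigma$.

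Put leg $0$ at $\bar v$. By Proposition 5.3, the first modification only changes the level structure, by an element of $\mathfrak g_{\bar v}$.

Let $\mathcal P$ classify $\mathcal G^\flat$-shtukas with legs $I$, together with a lift $\mathcal E_0$ of the initial bundle to $\mathcal G$. Transporting $\mathrm{Frob}^*\mathcal E_0$ along the shtuka gives a second lift $\mathcal E_1$. The difference of the two lifts is a map $\mathcal P\to\mathbf V$, whose zero fiber is the stack $\mathrm{Sht}$ of $\mathcal G$-shtukas with legs $I$. Translating $\mathcal E_0$ by $b$ changes the difference by $\mathrm{Frob}(b)-b$. Therefore
$$\mathcal P=(\mathrm{Sht}\times\mathbf V)/\mathbf V(\mathbb F_q),$$
and the difference map is the Lang isogeny of $\mathbf V$.

Our coefficient sheaf is $\mathcal S_W$ tensored with the pullback to $\mathcal P$ of $\mathcal F$, extended by zero from $\mathfrak g_{\bar v}$. The morphism $\bar\theta$ comes from a morphism $E_0\to\mathcal F[2](1)$. By the Künneth formula, before taking $\chi$-parts, the direct image is
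$$\bigoplus_{\chi'}\mathcal H_W^{\chi'}\otimes R\Gamma_c(\mathfrak g_{\bar v},\mathcal F\otimes\mathcal L_{\lambda'}).$$
Here $\chi'$ runs over the characters of $\mathbf V(\mathbb F_q)$, and $\mathcal H_W^{\chi'}$ is the $\chi'$-part of the cohomology of $\mathrm{Sht}$. Up to sign, $\lambda'$ is the $\bar v$-component of the linear form defining $\chi'$.

This proves the first claim. The morphism $\bar\theta$ respects the sum and acts on the second factors. For $\chi'=\chi$ the form $\lambda'$ is principal, so Lemma 5.2 proves the second claim. ∎

Let $\mathrm{pr}^\circ$ be the restriction of $\mathrm{pr}$ to $U\times U^I$. By (S2), each $\mathcal A^j$ is geometrically a union of iterated extensions of external products. So the sheaves $R^i\mathrm{pr}^\circ_!\mathcal A^j$ are ind-lisse, and they vanish for $i\ne1,2$. We have exact sequences of ind-lisse sheaves
$$0\to R^2\mathrm{pr}^\circ_!\mathcal A^j\to R^{j+2}\mathrm{pr}^\circ_!\mathcal A\to R^1\mathrm{pr}^\circ_!\mathcal A^{j+1}\to0,\tag{6.2}$$
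$$\mathcal D^{j+1}\to R^{j+2}\mathrm{pr}^\circ_!\mathcal A\to R^{j+2}\mathrm{pr}_*\bar{\mathcal H}_W\to\mathcal D^{j+2},\tag{6.3}$$
where $\mathcal D$ is the direct image of $\bar{\mathcal H}_W|_{\Sigma\times U^I}$.

By Lemma 6.1, $\bar\theta$ sends $\mathcal H^j_W$ into the image of the middle arrow of (6.3). So every class $\theta m$ lifts to compactly supported cohomology of $\bar U$. Since $R^0\mathrm{pr}^\circ_!\mathcal A^{j+2}=0$, it follows that:

**(6.4)** *The morphism $\theta$ induces zero on cohomology sheaves over $U\times U^I$.*

The sheaf $\mathcal D^{j+1}$ has weights $\le j+1$. So the middle arrow of (6.3) is injective on $\mathrm{gr}_{j+2}$, and the lift is unique in top weight. We obtain a canonical map
$$\theta_c:\mathrm{gr}_j\mathcal H^j_W\to(\mathrm{gr}_{j+2}R^{j+2}\mathrm{pr}^\circ_!\mathcal A)(1).$$

Let $H^j_W$ be the fiber of $\mathrm{gr}_j\mathcal H^j_W$ at $(y,\dots,y)$. By (W), the sequence (6.2) gives an exact sequence
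$$0\to(H^j_{A\boxtimes W})_{\Gamma_0}\to(\mathrm{gr}_{j+2}R^{j+2}\mathrm{pr}^\circ_!\mathcal A)_y(1)\to H^1(\bar U,H^{j+1}_{A\boxtimes W})(1).\tag{6.5}$$
Coinvariants and cohomology are taken along leg $0$. Thus $\theta_c$ induces two operators:
$$\partial:H^j_W\to H^1(\bar U,H^{j+1}_{A\boxtimes W})(1),\qquad\delta:\ker\partial\to(H^j_{A\boxtimes W})_{\Gamma_0}.$$

The operator $\partial$ can be described without compact supports. By (6.4), the class $\theta m\in H^{j+2}(\bar U,\mathcal A)(1)$ lies in $H^1(\bar U,\mathcal A^{j+1})(1)$. Projecting the coefficients to $\mathrm{gr}_{j+1}$ gives $\partial m$.

**Proposition 6.6.** *The maps $\partial$ and $\delta$ are functorial in $W$. They commute with fusion, with $\Gamma_0^I$, and with the total Frobenius. If $I=\{1\}\sqcup I'$ and $W=V\boxtimes W'$, then*
$$\partial F_1=F_1\partial,\qquad\delta F_1-F_1\delta=c_VF_1.$$

*Proof.* The first assertions hold because $\theta_c$ is a morphism of Weil sheaves on $U^I$, induced by a morphism on leg $0$ alone.

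The partial Frobenius $F_1$ is induced by the rotation from the order $(1,0,I')$ to the order $(0,I',1)$. This rotation is defined for every position of leg $0$ in $X$, and it does not alter the modification at leg $0$. Hence
$$F_1\,\bar\theta^{(0,I',1)}=\bar\theta^{(1,0,I')}F_1.$$
Now $\bar\theta^{(0,I',1)}=\bar\theta$, while $\bar\theta^{(1,0,I')}=\bar\theta-\mathrm{Gys}(c_V)$ by Lemma 4.2. On cohomology sheaves, the Gysin map factors through $R^2\mathrm{pr}_!^\circ\mathcal A^j(1)$, and there it is the projection to coinvariants. Both formulas follow from (6.5). ∎

## 7. The connection

Let $\sigma$ be a parameter occurring, in the sense of (S4), in the $\chi$-isotypic cusp forms that are unramified outside $\Sigma$. Put
$$\sigma_0=\sigma|_{\Gamma_0},\qquad L=Z_{\hat G}(\sigma_0),\qquad S=Z_{\hat G}(\sigma),\qquad s_\sigma=\sigma(\varphi).$$
The groups $L$ and $S$ are reductive, possibly disconnected. The variety
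$$Y=\{s\in\hat G: s\sigma_0(\gamma)s^{-1}=\sigma_0(\varphi\gamma\varphi^{-1})\text{ for all }\gamma\in\Gamma_0\}=Ls_\sigma$$
parametrizes the extensions of $\sigma_0$ to $\Gamma$.

The group $L$ acts on $Y$ by conjugation. Since $\sigma$ is semisimple, the orbit of $s_\sigma$ is closed [Ri]. Its stabilizer is $S$, and its normal space is the adjoint representation $\mathfrak s$. The vector fields $s\mapsto\xi s$, for $\xi\in\mathfrak l$, trivialize the tangent bundle of $Y$.

**Lemma 7.1.** *There are $L$-equivariant quasi-coherent sheaves $M^j$ on $Y$ such that $(M^j\otimes W)^L$ is a canonical direct summand of $H^j_W$. On this summand, $\gamma\varphi^k$ in the $i$-th copy of $\Gamma$ acts by $\sigma_0(\gamma)s^k$ through the $i$-th copy of $\hat G$, where $s$ is the universal point of $Y$.*

*Let $M^j_\sigma\subset M^j$ consist of the sections supported on the fiber of $Y\to Y/\!/L$ through $s_\sigma$. Then every $(M^j_\sigma\otimes W)^L$ is finite-dimensional, and $(M^0_\sigma)^L\ne0$.*

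*Proof.* We begin as in [LZ]. Put $\mathcal M=\bigoplus_VH^j_V\otimes V^*$, with $V$ running over the irreducible representations of $\hat G$. By fusion, $H^j_W=(\mathcal M\otimes W)^{\hat G}$.

The action of $(\gamma,1)$ on the spaces $H^j_{V\boxtimes V'}$, for variable $V'$, defines an automorphism $\gamma_V$ of $\mathcal M\otimes V$, natural in $V$. Using three legs, we see that $\gamma_V$ commutes with $\gamma'_{V'}$ and that $\gamma_{V\otimes V'}=\gamma_V\gamma_{V'}$. So the matrix entries of the $\gamma_V$ make $\mathcal M$ a $\hat G$-equivariant quasi-coherent sheaf on the affine scheme $\mathrm{Hom}(\Gamma,\hat G)$ of abstract homomorphisms. Invariant functions act by excursion operators.

Let $\mathcal M_1\subset\mathcal M$ be finite-dimensional and $\hat G$-stable. Let $R$ be the quotient of $\mathcal O(\mathrm{Hom}(\Gamma_0,\hat G))$ by the annihilator of $\mathcal M_1$, and take $V$ faithful. By (S2) and (W), $\mathcal M_1\otimes V$ generates a finite-dimensional semisimple representation of $\Gamma_0$. Let $Q$ be its algebraic monodromy group, which is reductive.

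The ring $R$ embeds in $\mathrm{Hom}_E(\mathcal M_1,\mathcal M)$. So the matrix entries of the universal map $\Gamma_0\to\hat G(R)$ lie in $\mathcal O(Q)\otimes R$, and that map extends to a homomorphism $Q_R\to\hat G_R$. The scheme $\mathrm{Hom}(Q,\hat G)$ is smooth, and its $\hat G$-orbits are open [Br]. They are closed in $\mathrm{Hom}(\Gamma_0,\hat G)$ by [Ri].

Hence $\mathcal M$ is a direct sum of equivariant sheaves on reduced closed orbits in $\mathrm{Hom}(\Gamma_0,\hat G)$. Take the summand on the orbit $\hat G/L$ of $\sigma_0$, and let $M^j$ be its fiber at $\sigma_0$. This proves the first statement.

By (S3), $(M^j_\sigma\otimes W)^L$ is a submodule of a finitely generated module over a Noetherian Hecke algebra. A maximal ideal acts locally nilpotently on it, so it is finite-dimensional.

Finally, take a $\chi$-isotypic cuspidal eigenvector of the excursion operators with parameter $\sigma$. Every point of its support has semisimplification $\sigma$. So it lies in $(M^0_\sigma)^L$. ∎

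By Proposition 6.6, $\partial$ and $\delta$ induce maps on the sheaves $\mathcal M$ that are linear over $\mathcal O(\mathrm{Hom}(\Gamma_0,\hat G))$. Taking fibers at $\sigma_0$ gives $L$-equivariant maps
$$\partial:M^j\to\mathfrak h\otimes M^{j+1},\qquad\nabla:K^j:=\ker\partial\to\mathfrak l^*\otimes M^j.$$
Here $\mathfrak h=H^1(\bar U,A_{\sigma_0})(1)$ is finite-dimensional, and we have identified the $\sigma_0$-coinvariants of $A$ with $\mathfrak l^*$.

A *strong connection* on an equivariant sheaf is an equivariant connection such that differentiation along the vector field generated by a Lie algebra element $\eta$ is minus the action of $\eta$. It is not required to be flat. The structure sheaf with its usual differential is an example.

**Theorem 7.2.**

1. *The map $\partial$ is $\mathcal O(Y)$-linear, and its components in a basis of $\mathfrak h$ anticommute.*
2. *We have $\nabla(K^j)\subset\mathfrak l^*\otimes K^j$.*
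3. *The map $\nabla$ is a strong connection on $K^j$.*

*Proof.* (1) Linearity follows from $\partial F_1=F_1\partial$.

Take $m\in\mathcal H^j_{W,y}$ and add two legs labelled $A$, both moving in $U$. Write $\mathcal Q$ for the restriction of $\mathcal H_{A\boxtimes A\boxtimes W}$ to $\bar U^2\times y$. We omit Tate twists. Applying $\theta$ on both new legs gives a class in $H^{j+4}(\bar U^2,\mathcal Q)$ for each of their two orders. The transposition of the legs exchanges the two classes.

The two morphisms of Satake sheaves agree off the diagonal. So they differ by the Gysin image of a morphism $\mathbf 1\to\mathcal S_{A\otimes A}[2]$, which factors through $\theta$ by (4.1). By (6.4), the difference of the classes is the Gysin image of a class on the diagonal with coefficients in $\tau_{\le j+1}\mathcal Q$. It therefore comes from $H^{j+4}(\bar U^2,\tau_{\le j+1}\mathcal Q)$. This group is zero, because $U^2$ is an affine surface. So the two classes are equal, and invariant under the transposition.

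Applying (6.4) to each leg in turn shows that this class comes from $H^2(\bar U^2,\mathcal Q^{j+2})$, and that its image in $H^2(\bar U^2,\mathrm{gr}_{j+2}\mathcal Q^{j+2})$ is $\partial\partial m$. This image is well defined. The indeterminacy comes from $H^0(\bar U^2,\mathcal Q^{j+3})$, which has weights $\le j+3$, while the target has weights $\ge j+4$.

On the summand of Lemma 7.1, the target is $(\mathfrak h\otimes\mathfrak h\otimes M^{j+2}\otimes W)^L$. The transposition acts on $A\otimes A$ by the ordinary flip, since $\mathcal S_A$ lives on the neutral component. It acts on $\mathfrak h\otimes\mathfrak h$ by minus the flip, since $\mathfrak h$ has cohomological degree one. So $\partial\partial$ takes values in $\Lambda^2\mathfrak h\otimes M^{j+2}$.

(2) Let $m\in\mathcal H^j_{W,y}$ satisfy $\partial m=0$. Lift $\delta m$ to $m'\in\mathcal H^j_{A\boxtimes W,(y,y)}$. We must show that $\partial m'$ vanishes after taking coinvariants along leg $0$. Consider the complexes of weights $\le0$
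$$P_1=\mathcal H_{W,y}\xrightarrow{\ \bar\theta\ }P_3=R\Gamma(\bar X\times y,\bar{\mathcal H}_W)[2](1)\xleftarrow{\ \mathrm{Gys}\ }P_2=\mathcal H_{A\boxtimes W,(y,y)}.$$
By the definition of $\delta$, the class $\bar\theta m-\mathrm{Gys}\,m'\in H^j(P_3)$ has weights $<j$.

Insert a further leg, labelled $A$ and moving in $U$, directly after leg $0$. This gives complexes $Q_1\to Q_3\leftarrow Q_2$ on $\bar U$, of weights $\le0$, with ind-lisse cohomology sheaves. Applying $\theta$ on the new leg gives morphisms from the constant complexes $P_i$ to $Q_i[2](1)$. These commute with the horizontal maps, which act only on leg $0$.

The description of $\partial$ without compact supports applies to any class in $H^j(P_i)$ whose image in $H^0(\bar U,Q_i^{j+2})(1)$ is zero. It is natural, and its target $H^1(\bar U,\mathrm{gr}_{j+1}Q_i^{j+1})(1)$ has weights $\ge j$. So it kills classes of weights $<j$. For $P_2$ it agrees with our earlier $\partial$, because the order of the legs is irrelevant over $\bar U\setminus y$, and $H^0$ and $H^1$ of a lisse sheaf restrict injectively to that open set. Hence
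$$\mathrm{Gys}\,\partial m'=\partial\,\mathrm{Gys}\,m'=\partial\bar\theta m=\bar\theta\partial m=0.$$

By (6.3) and (6.5), the map $\mathrm{gr}_{j+1}Q_2^{j+1}\to\mathrm{gr}_{j+1}Q_3^{j+1}$ is the projection to coinvariants followed by an injection. An injection of pure lisse sheaves splits geometrically, so it is injective on $H^1$. This proves (2).

(3) Proposition 6.6, for all $W'$, gives
$$[\nabla_\xi,s_V]=\xi_Vs_V\quad\text{on }K^j\otimes V,\qquad\xi\in\mathfrak l,$$
where the subscript denotes the action on $V$. The entries of the matrices $s_V$ generate $\mathcal O(Y)$. So this is the Leibniz rule for the vector field $s\mapsto\xi s$.

Extend $\xi\mapsto\nabla_\xi$ linearly over $\mathcal O(Y)$, and let $z\in(K^j\otimes V)^L$. The total Frobenius acts on the source of $\delta$ by $s_V$, and on the target by $\mathrm{Ad}^*(s)\otimes s_V$. Since $\delta$ commutes with it,
$$\nabla_{\mathrm{Ad}(s)\eta}(s_Vz)=s_V\nabla_\eta z\qquad(\eta\in\mathfrak l).$$
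By the Leibniz rule, the left side is $s_V(\eta_Vz+\nabla_{\mathrm{Ad}(s)\eta}z)$. Since $z$ is invariant, we get
$$\nabla_{\eta-\mathrm{Ad}(s)\eta}\,z=\eta_Vz=-\eta_{K^j}z.$$
The vector field $(\eta-\mathrm{Ad}(s)\eta)s=\eta s-s\eta$ is the one generated by $\eta$. Every irreducible representation of $L$ occurs in some $V$, so the coefficients of the vectors $z$ span $K^j$. ∎

## 8. Connections supported on one fiber

**Lemma 8.1.** *Let $K$ be an $L$-equivariant quasi-coherent sheaf on $Y$ with a strong connection, supported on the fiber of $Y\to Y/\!/L$ through $s_\sigma$. Suppose that $(K\otimes V)^L$ is finite-dimensional for all $V\in\operatorname{Rep}\hat G$.*

1. *If $K\neq0$, then $\mathfrak s^S=0$.*
2. *If $K^L\ne0$, then $\mathfrak s=0$.*

*Proof.* Luna's slice theorem [Ln] identifies, equivariantly, the formal neighborhood of the fiber with the formal neighborhood of the null fiber in $L\times^S\mathfrak s$. Restricting to $\mathfrak s$, we may replace $K$ by an $S$-equivariant sheaf on $\mathfrak s$ with a strong connection, supported on the nilpotent cone. The spaces $(K\otimes V)^L$ become $(K\otimes V)^S$.

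(1) If $\mathfrak s^S\ne0$, choose an invariant vector $\xi$ and an invariant linear form $x$ with $x(\xi)=1$. Then $[\nabla_\xi,x]=1$ on each $(K\otimes V)^S$. Taking traces shows that all these spaces vanish, so $K=0$.

(2) Suppose that $d=\dim\mathfrak s>0$. Choose coordinates $x_i$ that are orthonormal for the Killing form of $\hat{\mathfrak g}$, with corresponding operators $\nabla_i$. The operators
$$\mathsf Q=\sum x_i^2,\qquad\Delta=\sum\nabla_i^2,\qquad\mathrm{Eu}=\sum x_i\nabla_i$$
preserve $K^S$. The Leibniz rule alone gives $[\Delta,\mathsf Q]=4\,\mathrm{Eu}+2d$. So the eigenvalues of $\mathrm{Eu}$ on $K^S$ have average $-d/2$. We obtain a contradiction by showing that each eigenvalue is a rational number less than $-d/2$.

Let $0\neq m\in K^S$ satisfy $\mathrm{Eu}\,m=\beta m$. Choose $e$ in an orbit of maximal dimension in the support of $m$. Choose an $\mathfrak{sl}_2$-triple $(e,h,e^-)$, taken to be zero if $e=0$. Let $\mathcal T=e+\mathfrak s^{e^-}$ be the Slodowy slice.

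The vector field $\zeta(x)=x-\frac12[h,x]$ is tangent to $\mathcal T$. In suitable linear coordinates centered at $e$, it equals $\sum_aw_au_a\,\partial/\partial u_a$, where $w_a=1+k_a/2$ and the $k_a$ are the highest weights of $\mathfrak s$ under $\mathfrak{sl}_2$. Since $\sum(k_a+1)=d$,
$$\sum_aw_a=\tfrac12(d+\dim\mathcal T)>d/2.$$
The connection is strong and $m$ is invariant, so $\nabla_\zeta m=\beta m$.

Let $\bar m$ be the image of $m$ in $K|_{\mathcal T}$, which carries the restricted connection. The map $S\times\mathcal T\to\mathfrak s$ is smooth. So the support of $\bar m$ is $\mathcal T\cap\operatorname{supp}m$, which equals $\{e\}$ by the choice of $e$.

Choose a monomial $b$ in the $u_a$, of maximal degree, such that $m'=b\bar m\ne0$. Then $u_am'=0$ for all $a$. If $\zeta(b)=wb$, then $w\ge0$ and $\nabla_\zeta m'=(\beta+w)m'$. On the other hand,
$$\nabla_\zeta m'=\sum_aw_a(\nabla_{\partial/\partial u_a}u_a-1)m'=-\Big(\sum_aw_a\Big)m'.$$
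Hence $\beta=-w-\sum w_a<-d/2$. ∎

## 9. Proofs of the main results

**Proposition 9.1.** *The parameter $\sigma$ of §7 is elliptic, and $V\circ\sigma$ is pure of weight $0$ for every $V\in\operatorname{Rep}\hat G$.*

*Proof.* *Purity.* The components of $\partial$ are finitely many anticommuting operators on the nonzero graded module $\bigoplus_jM^j_\sigma$. So they have a nonzero common kernel: $K^j\cap M^j_\sigma\ne0$ for some $j$. By Theorem 7.2 and the Leibniz rule, this subsheaf is stable under $\nabla$. Lemmas 7.1 and 8.1(1) give $\mathfrak s^S=0$.

Let $\mathbf M$ be the Zariski closure of $\sigma(\Gamma)$, and $\mathbf M_0$ that of $\sigma(\Gamma_0)$. The identity component of $\mathbf M_0$ is semisimple [De, 1.3.9], and $\mathbf M/\mathbf M_0$ is commutative. So the center $\mathfrak z$ of $\operatorname{Lie}\mathbf M$ embeds in $\operatorname{Lie}(\mathbf M/\mathbf M_0)$, and is therefore centralized by $\mathbf M$. It is also centralized by $S$. Hence $\mathfrak z\subset\mathfrak s^S=0$.

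Thus every character of $\mathbf M$ has finite order. In particular, each irreducible constituent of $V\circ\sigma$ has determinant of finite order. By [LL, Théorème VII.6], it is pure of weight $0$.

*Ellipticity.* Let $x$ be a place of $U$. On $(M^j_\sigma\otimes V)^L$, the element $\mathrm{Frob}_x$ acts by a matrix over $\mathcal O(Y)$ whose characteristic polynomial has coefficients in $\mathcal O(Y)^L$. By Cayley–Hamilton, its eigenvalues on this space are eigenvalues of $\sigma(\mathrm{Frob}_x)$ on $V$. So they have weight $0$. But $H^j_V$ is pure of weight $j$. Hence $M^j_\sigma=0$ for $j\ne0$.

It follows that $\partial$ vanishes on $M^0_\sigma$, so all of $M^0_\sigma$ carries a strong connection. Since $(M^0_\sigma)^L\ne0$, Lemma 8.1(2) gives $\mathfrak s=0$. ∎

**Proof of Theorem A.** A parameter is elliptic exactly when it has no invariants in $[\hat{\mathfrak g},\hat{\mathfrak g}]$. By Chebotarev, this semisimple Galois representation is determined by the Satake parameters. So it suffices to treat one parameter of $\pi$.

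Suppose that $G$ is semisimple. For a large power $n$ of $p$, Lemma 3.1 gives a nonzero $f\in\pi$ that is unramified outside $\Sigma$ and transforms by principal types of depth $n$ at $\Sigma$. A nonzero component of $f$ in the decomposition (S4) has the same types and Hecke eigenvalues. Its parameter is a parameter of $\pi$, and it is elliptic by Proposition 9.1.

Now let $G$ be reductive, with derived group $G'$. Choose $\Sigma$ containing the ramified places and so large that $\mathrm{Pic}(U)=0$. Applying Lemma 3.1 to $\pi_v|_{G'(F_v)}$, choose a nonzero $f\in\pi$ that is unramified outside $\Sigma$ and transforms by principal types of $G'$ at $\Sigma$. Since $G$ is split and $\mathrm{Pic}(U)=0$,
$$G(\mathbb A)=G(F)\,G'(\mathbb A)\prod_{v\in\Sigma}T(F_v)\prod_{x\notin\Sigma}T(\mathcal O_x).$$
So some translate of $f$ by $\prod_{v\in\Sigma}T(F_v)$ has nonzero restriction $f'$ to $G'(\mathbb A)$.

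The function $f'$ is a cusp form and again transforms by principal types. Outside $\Sigma$, its Satake parameters are the images of those of $\pi$ in $\hat G'=\hat G/Z(\hat G)^\circ$. As above, they match an elliptic parameter for $G'$. Since $\operatorname{Lie}\hat G'=[\hat{\mathfrak g},\hat{\mathfrak g}]$, the theorem follows. ∎

**Proof of Corollary B.** Let $\mathcal V$ be the Galois representation on $[\hat{\mathfrak g},\hat{\mathfrak g}]$ attached to $\pi$. It is semisimple and has no invariants. By the proof of Proposition 9.1, its constituents have determinants of finite order.

(1) At each unramified place of $\pi$, the representation $\mathcal V$ is unramified and matches the Satake parameter [VL]. It is pure of weight $0$ there [LL]. So every root of $\hat G$ has absolute value $1$ on the Satake parameter. The central character has finite order, so $\pi_v$ is tempered.

(2) The partial $L$-function is
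$$\frac{\det(1-q^{-s}\mathrm{Frob}\mid H^1_c(\bar U,\mathcal V))}{\det(1-q^{-s}\mathrm{Frob}\mid H^2_c(\bar U,\mathcal V))}.$$
The numerator is nonzero at $s=1$, because $H^1_c$ has weights $\le1$. The denominator is nonzero there, because $\mathcal V$ has no $\Gamma$-coinvariants.

(3) A cuspidal representation of a Levi subgroup $M$ is an unramified twist of one whose central character has finite order. By [VL], it has a parameter on the Weil group with values in $\hat M$. If $M\neq G$, this parameter fixes the nonzero subspace $\operatorname{Lie}Z(\hat M)\cap[\hat{\mathfrak g},\hat{\mathfrak g}]$. Semisimple Weil representations are determined by their Frobenius characteristic polynomials. So agreement of the Satake parameters would give invariants in $\mathcal V$, a contradiction. ∎
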